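\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}

\def\a{\mathfrak a}
\def\b{\mathfrak b}
\def\c{\mathfrak c}
\def\m{\mathfrak m}
\def\n{\mathfrak n}
\def\p{\mathfrak p}
\def\q{\mathfrak q}
\def\P{\mathfrak P}
\def\M{\mathfrak M}
\def\H{\mathrm H}
\def\W{\mathrm W}
\def\perf{\mathrm{perf}}
\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\adeg}{adeg}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Multiplicity versus Loewy length and reduction number]
{Multiplicity versus the Loewy length and the reduction number of parameter ideals}
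\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{{\em Mathematics Subject Classification:} 13H15, 13A30, 13D40, 13F35.}

\begin{abstract}
It is proved that $\m^{e}\subseteq Q$ for every parameter ideal $Q$ of
multiplicity $e$ in an unmixed Noetherian local ring, and that
$I^e=QI^{e-1}$ whenever $Q$ is a reduction of $I$. Both bounds are sharp, and
nothing is assumed about the depth, the dimension or the characteristic.
Reduction numbers of arbitrary ideals are bounded by the multiplicities of
blowup algebras, and the bound of Vasconcelos by the arithmetic degree is
extended to all characteristics. In Cohen--Macaulay rings a linear bound in
terms of the first Hilbert coefficient is obtained.
\end{abstract}

\maketitle

\section{Introduction}

Fix a Noetherian local ring $(A,\m)$ of dimension $d>0$, and write $\ell_A$
for length. The Hilbert coefficients $e_i(I)$ of an $\m$-primary ideal $I$ are
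defined by the formula
$$\ell_A(A/I^{n+1})=\sum_{i=0}^d(-1)^ie_i(I)\binom{n+d-i}{d-i},$$
valid for large $n$. The ring $A$ is called \emph{unmixed} when all associated
primes of its completion $\widehat A$ have dimension $d$.

If $Q$ is a parameter ideal in a Cohen--Macaulay ring, then
$\ell_A(A/Q)=e_0(Q)$. Ghezzi, Goto, Hong, Ozeki, Phuong and Vasconcelos
\cite{GGHOPV} proved that an unmixed ring is Cohen--Macaulay precisely when
$e_1(Q)=0$. In the other unmixed rings $e_1(Q)$ is negative, and both $-e_1(Q)$
and $\ell_A(A/Q)$ can be arbitrarily large while $e_0(Q)=2$ (Example
\ref{examples}). Their theorem is part of a program of recovering the structure
of $A$ from Hilbert coefficients. Two basic measures of that structure are the
\emph{Loewy length} $\min\{n\mid\m^n\subseteq Q\}$ and, for a reduction $J$ of
an ideal $I$, the \emph{reduction number}
$r_J(I)=\min\{n\mid I^{n+1}=JI^n\}$. One may ask how far they are affected by
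the failure of Cohen--Macaulayness.

\begin{prob}\label{prob}
Let $A$ be unmixed and let the parameter ideal $Q$ be a reduction of $I$. Can
the Loewy length of $A/Q$ and the number $r_Q(I)$ be bounded in terms of
$e_0(Q)$ alone?
\end{prob}

For $e_0(Q)=1$ the answer is Nagata's theorem that $Q=\m$ \cite[(40.6)]{N}. For
Cohen--Macaulay rings with infinite residue field, Sally \cite{S} found a
minimal reduction with $r_Q(\m)\le d!\,e_0(\m)-1$. Vasconcelos improved this,
apart from trivial cases, to
$r_Q(I)\le d\,e_0(I)/o-2d+1$ for a suitable $Q$ when $I\subseteq\m^o$
\cite[Chapter 2]{V3}. Outside the Cohen--Macaulay case, bounds of this kind
replace the multiplicity by an extended degree, which involves the local
cohomology of $A$ \cite{DGV}. The solution of the St\"uckrad--Vogel conjecture
\cite{KMQSY} bounds the Loewy length by $C\cdot e_0(Q)$, with a constant $C$
that depends on the ring.

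The closest earlier result is due to Vasconcelos \cite{V2}. He used the
Cayley--Hamilton theorem to show that the reduction number of a standard graded
algebra over a field of characteristic zero is less than its arithmetic degree.
His method also answers Problem \ref{prob} for rings containing $\mathbb Q$,
and we claim no novelty in that case. It meets two obstacles in general. It
controls the powers $a^e$, and in characteristic $p$ these need not generate
$\m^e$. In mixed characteristic there is usually no regular subring whose
maximal ideal generates $Q$, so that no characteristic polynomial is available.

In Section 2 we remove both obstacles and obtain the optimal answer. The number
$\adeg_I(A)$ below is the arithmetic degree, recalled in that section.

\medskip
\noindent{\bf Theorem 2.1} \;
Let $(A,\m)$ be a Noetherian local ring and let $I$ be an $\m$-primary ideal.
\begin{enumerate}
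\item[(a)] If $A$ is unmixed, then $\m^{e_0(I)}\subseteq I$.
\item[(b)] In general, $\m^{\adeg_I(A)}\subseteq I$.
\end{enumerate}
\medskip

In particular the theorem of \cite{V2} holds over every field (Corollary
\ref{graded}). The proof writes down, for any $e=e_0(I)$ elements $a_\nu\in\m$
of a complete domain, a relation
$$(a_1-\beta_1)(a_2-\beta_2)\cdots(a_e-\beta_e)=0$$
over a suitable extension, and then descends it. In equal characteristic the
$\beta_\nu$ are eigenvalues, and the descent uses Hochster's direct summand
theorem \cite{H}. In mixed characteristic they are constructed in a ring of
Witt vectors, where the equation of a hypersurface of multiplicity $e$ splits
into $e$ factors of the form $p+[\lambda]$.

This construction occupies Section 3. It is self-contained, but its ingredients
have known models. The splitting imitates the factorization theorem of Fargues
and Fontaine \cite{FF}. Lemma \ref{roots} (b) is a weak form of Andr\'e's
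flatness lemma \cite{An}. The localization of an infinite product in Lemma
\ref{prime} is a device of Gabber \cite{Ga}. Related arguments occur in Dietz's
work on seeds \cite{D} and in Ma's deduction of the direct summand theorem from
the flatness lemma \cite{Ma}.

Section 4 applies Theorem 2.1 to the Rees algebra $\mathcal R(I)$ and the
associated graded ring $\mathrm G(I)$. We write $e(\,\cdot\,)$ for their
multiplicities at the graded maximal ideal.

\medskip
\noindent{\bf Theorem 4.1} \;
Let $A$ be unmixed, let $I$ be a proper ideal of positive height, and let $J$
be any reduction of $I$.
\begin{enumerate}
\item[(a)] $r_J(I)<\min\{e(\mathcal R(I)),\,e(\mathrm G(I))\}$.
\item[(b)] If $I$ is $\m$-primary, then $r_J(I)\le e_0(I)-1$.
\item[(c)] If $I$ is $\m$-primary and $I\subseteq\m^o$ with $o\ge2$, then
$r_J(I)<e_0(I)/(o-1)$.
\end{enumerate}
\medskip

To our knowledge (b) is new in positive and in mixed characteristic even for
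the maximal ideal of a Cohen--Macaulay ring.

In Section 5 we turn to the first Hilbert coefficient. For unmixed rings we get
$r_Q(\m)\le e_1(\m)-e_1(Q)$. For Cohen--Macaulay rings we prove that
$r_Q(I)<2e_1(I)$ whenever $I\ne Q$, in every dimension and characteristic
(Theorem \ref{chern}). This falls short of the bound
$r_Q(I)\le e_1(I)-e_0(I)+\ell_A(A/I)+1$, which Rossi \cite{R} proved for
$d\le2$ and which is expected in all dimensions. We do not prove that bound.

Throughout, $e_0(I,B)$ is the multiplicity of $IB$ in a local $A$-algebra $B$,
and it equals $1$ when $B$ is a field. We shall use the fact that a homomorphic
image of a regular local ring is unmixed as soon as all its own associated
primes have the same dimension \cite[Theorem 2.1.15]{BH}.

\section{The multiplicity bound}

This section solves the first half of Problem \ref{prob}. For a Noetherian ring
$R$ and $\p\in\Ass(R)$, let $n_\p$ be the length of the $R_\p$-module
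$\H^0_{\p R_\p}(R_\p)$. The \emph{arithmetic degree} of $A$ with respect to an
$\m$-primary ideal $I$ is
$$\adeg_I(A)=\sum_{\p\in\Ass(\widehat A)}n_\p\,e_0(I,\widehat A/\p).$$
If $A$ is unmixed, then $\adeg_I(A)=e_0(I)$ by the associativity formula.

\begin{thm}\label{main}
Let $(A,\m)$ be a Noetherian local ring and let $I$ be an $\m$-primary ideal.
\begin{enumerate}
\item[{\rm (a)}] If $A$ is unmixed, then $\m^{e_0(I)}\subseteq I$.
\item[{\rm (b)}] In general, $\m^{\adeg_I(A)}\subseteq I$.
\end{enumerate}
\end{thm}

The reduction to domains rests on an elementary observation.

\begin{lem}\label{product}
In a Noetherian ring $R$ one has $\prod_{\p\in\Ass(R)}\p^{n_\p}=(0)$.
\end{lem}

\begin{proof}
Suppose that the product $N$ is not zero, and let $\q$ be minimal in its
support. Then $\q\in\Ass(R)$. Write $N=\q^{n_\q}N'$, where $N'$ is the product
of the other factors. For every prime $\q'\subsetneq\q$ we have
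$N'_{\q'}=N_{\q'}=(0)$. Hence $N'_\q\subseteq\H^0_{\q R_\q}(R_\q)$, a module
killed by $\q^{n_\q}$. Thus $N_\q=(0)$, a contradiction.
\end{proof}

The next proposition replaces the characteristic polynomial in mixed
characteristic. It is proved in Section 3. We denote rings of Witt vectors by
$\W(\,\cdot\,)$.

\begin{prop}\label{key}
Let $k$ be a perfect field of characteristic $p>0$, and let
$P=\W(k)[[X_1,\dots,X_d]]$, with maximal ideal $\n$. Let $F\in P$ have constant
term of $p$-adic valuation $e\ge1$, and let $g,u_1,\dots,u_e\in P$. Suppose
that each $u_\nu$ satisfies a relation
$$u_\nu^n+c_1gu_\nu^{n-1}+\cdots+c_ng^n\in FP\qquad(n\ge1,\ c_j\in\n),$$
where $n$ and the $c_j$ may depend on $\nu$. Then there are a $P$-algebra $B$,
elements $\beta_1,\dots,\beta_e\in B$, a perfect field $\kappa$ of
characteristic $p$, and a ring homomorphism $\rho:B\to\W(\kappa)$ with the
following properties.
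\begin{enumerate}
\item[{\rm (a)}] $p,X_1,\dots,X_d$ is a regular sequence on $B$.
\item[{\rm (b)}] $\rho(X_i)=0$ for all $i$, and $\rho(\beta_\nu)=0$ for all $\nu$.
\item[{\rm (c)}] $\prod_{\nu=1}^e(u_\nu-g\beta_\nu)\in FB$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem $\ref{main}$]
It is enough to prove (b), and we may assume that $A$ is complete. If
$\m^{e_0(I,A/\p)}\subseteq I+\p$ for every $\p\in\Ass(A)$, then Lemma
\ref{product} gives
$$\m^{\adeg_I(A)}\subseteq\prod_{\p\in\Ass(A)}(I+\p)^{n_\p}\subseteq I.$$
So we may assume that $A$ is a complete domain. The case of a field is trivial,
so let $d>0$.

The ring $A$ is finite and torsion-free over a complete regular local subring
$T$ with the same residue field. Choose a flat local map $T\to T'$ to a complete
regular local ring with algebraically closed residue field, such that the
maximal ideal of $T$ generates that of $T'$. Then $A'=A\otimes_TT'$ is a
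complete local ring with maximal ideal $\m A'$, and it is flat over $A$. It is
unmixed because it embeds into a free $T'$-module, and $e_0(I,A')=e_0(I)$. We
replace $A$ by $A'$ and repeat the first reduction.

Thus $A$ is a complete domain whose residue field $k$ is algebraically closed.
We may replace $I$ by a minimal reduction $Q=(x_1,\dots,x_d)$. Put $e=e_0(Q)$,
let $L$ be the fraction field of $A$, and take $a_1,\dots,a_e\in\m$. We must
show that $a_1\cdots a_e\in Q$.

\medskip

\noindent Suppose first that $A$ contains a field. Let
$T=k[[x_1,\dots,x_d]]\subseteq A$, with maximal ideal $\m_T$ and fraction field
$K$. Then $[L:K]=e$. Let $L'$ be a finite normal extension of $K$ containing
$L$, and let $T'$ be the integral closure of $T$ in $L'$. It is a local ring,
finite over $T$. Denote its maximal ideal by $\m'$.

All residue fields of the $L'$-algebra $L\otimes_KL'$ are equal to $L'$. As a
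module over itself this algebra therefore has a composition series of length
$e$, and $L$ acts on the $\nu$-th factor through a $K$-embedding
$\sigma_\nu:L\to L'$. Put $\beta_\nu=\sigma_\nu(a_\nu)\in\m'$. The element
$a_\nu\otimes1-1\otimes\beta_\nu$ kills the $\nu$-th factor, so that
$$\Pi=\prod_{\nu=1}^e(a_\nu\otimes1-1\otimes\beta_\nu)=0
\quad\text{in }L\otimes_KL'.$$

By \cite{H}, a regular ring containing a field is a direct summand of each of
its module-finite extensions. Let $\theta:T'\to T$ be $T$-linear with
$\theta(1)=1$. Since a power of $\m'$ lies in $\m_TT'$, there is a largest
$j\ge0$ with $\theta({\m'}^j)\not\subseteq\m_T$. Choose $c\in{\m'}^j$ such that
$\theta(c)$ is a unit. Then $\theta(c\m')\subseteq\m_T$. Extend $\theta$ to a
$K$-linear map $L'\to K$ and apply $1\otimes\theta$ to the equation
$(1\otimes c)\Pi=0$. The result is $\theta(c)a_1\cdots a_e\in\m_TA=Q$, as
required.

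\medskip

\noindent Suppose now that $A$ has mixed characteristic $(0,p)$, so that
$\W(k)\subseteq A$. For general generators of $Q$, the sequence
$p,x_2,\dots,x_d$ is a system of parameters. Then $L$ is a finite separable
extension of the fraction field of $\W(k)[[x_2,\dots,x_d]]$. Multiplying a
primitive element by a suitable nonzero element of this subring, we find a
primitive element $z\in\m Q$. There are only finitely many intermediate fields,
so $x_1+cz$ is primitive for some $c\in\mathbb Z$. We replace $x_1$ by this
element, which does not change $Q$.

Map $P=\W(k)[[X_1,\dots,X_d]]$ to $A$ by $X_i\mapsto x_i$. The kernel is a prime
of height one, say $FP$, and $A$ is a finite birational extension of $H=P/FP$.
Since $H$ is Cohen--Macaulay,
$$e=e_0((X_1,\dots,X_d),H)=\ell_P(P/(F,X_1,\dots,X_d)).$$
Hence the constant term of $F$ has valuation $e$. Choose $g\in P\setminus FP$
with $gA\subseteq H$, and choose $u_\nu\in P$ mapping to $ga_\nu$. A power of
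$a_\nu$ lies in $\n A$. By the determinant trick, $a_\nu$ is then a root of a
monic polynomial over $P$ whose other coefficients lie in $\n$. So Proposition
\ref{key} applies. With its notation, put
$$\Pi=\prod_{\nu=1}^e(a_\nu\otimes1-1\otimes\beta_\nu)\in A\otimes_PB.$$
Property (c) shows that $g^e\Pi=0$.

By the Artin--Rees lemma there is $N$ such that $\a=\m^N:_Ag^e$ is contained in
$Q$. Property (a) gives $\Tor_1^P(k,B)=(0)$, hence $\Tor_1^P(M,B)=(0)$ for every
$P$-module $M$ of finite length. The injection $A/\a\to A/\m^N$ given by $g^e$
thus stays injective after tensoring with $B$. It follows that $\Pi$ vanishes
in $(A/\a)\otimes_PB$, and so in $(A/Q)\otimes_PB$. Now apply $\rho$. By
property (b), the element $a_1\cdots a_e\otimes1$ vanishes in
$$(A/Q)\otimes_P\W(\kappa)=(A/Q)\otimes_{\W(k)}\W(\kappa).$$
As $\W(\kappa)$ is faithfully flat over $\W(k)$, we conclude that
$a_1\cdots a_e\in Q$.
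\end{proof}

We record two consequences. The first includes Nagata's theorem as the case
$e=1$.

\begin{cor}
Let $A$ be unmixed of embedding dimension $v$, and let $I$ be an $\m$-primary
ideal with $e_0(I)=e$. Then $\ell_A(A/I)\le\binom{v+e-1}{v}$.
\end{cor}

\begin{proof}
We have $\ell_A(A/I)\le\ell_A(A/\m^e)\le\binom{v+e-1}{v}$.
\end{proof}

In characteristic zero the next statement is the theorem of \cite{V2}.

\begin{cor}\label{graded}
Let $R$ be a standard graded algebra over a field, and put
$n=\sum_{\p\in\Ass(R)}n_\p\deg(R/\p)$. If $J$ is an ideal generated by linear
forms and $R/J$ is Artinian, then $R_n\subseteq J$.
\end{cor}

\begin{proof}
Let $\p\in\Ass(R)$. The localization of $R/\p$ at $R_+$ is unmixed, and $J$ has
multiplicity $\deg(R/\p)$ in it, because $J$ is a reduction of $R_+$. Theorem
\ref{main} gives $R_+^{\deg(R/\p)}\subseteq J+\p$. Now use Lemma \ref{product}.
\end{proof}

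\begin{ex}\label{examples}
Let $(T,\m_T)$ be a regular local ring of dimension $d>0$.
\begin{enumerate}
\item[(a)] For $A=T[Z]/(Z^e)$ and $Q=\m_TA$ we have $e_0(Q)=e$ and
$\m^{e-1}\not\subseteq Q$. Also $r_Q(\m)=e-1$. So Theorem \ref{main} (a) and
Theorem \ref{reduction} (b) are sharp for all $d$ and $e$, in every
characteristic.
\item[(b)] Let $d\ge2$. The idealization $A=T\ltimes\m_T^s$ is unmixed. For
$Q=\m_TA$ we have $e_0(Q)=2$, $e_1(Q)=-s$ and
$\ell_A(A/Q)=1+\binom{s+d-1}{d-1}$. Thus Theorem \ref{main} cannot be deduced
from a bound for the length of $A/Q$.
\item[(c)] Let $s\ge2$, let $A=T[Z]/(Z^s,\m_TZ)$ and let $Q=\m_TA$. Then
$e_0(Q)=1$, while $A/Q$ has Loewy length $s=\adeg_Q(A)$. So unmixedness cannot
be dropped from Theorem \ref{main} (a), and part (b) is sharp for these rings.
\end{enumerate}
\end{ex}

\section{Admissible algebras}

Our aim here is to prove Proposition \ref{key}, whose notation we keep. Put
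$T=k[[X_1,\dots,X_d]]$ and write $X$ for the sequence $X_1,\dots,X_d$. A regular
sequence is always required to generate a proper ideal. The rings in this
section need not be Noetherian.

If $R$ is a perfect ring of characteristic $p$, then $\W(R)$ is
$p$-torsion-free and $p$-adically complete, with $\W(R)/p\W(R)=R$. Each of its
elements has a unique expansion $\sum_{i\ge0}[w_i]p^i$, where $[\,\cdot\,]$ is
the Teichm\"uller map \cite[Chapter II]{Se}. We call the $w_i\in R$ its
\emph{digits}. The $p$-adic completion of
$\bigcup_n\W(k)[[X_1^{1/p^n},\dots,X_d^{1/p^n}]]$ is $\W(T_\perf)$, where
$T_\perf$ is the perfection of $T$. This gives a homomorphism
$P\to\W(T_\perf)$ with $X_i\mapsto[X_i]$. Hence $\W(R)$ is a $P$-algebra for
every perfect $T$-algebra $R$, functorially in $R$.

\begin{defn}
A $T$-algebra $R$ is \emph{admissible} if it is perfect and local, $X$ is a
regular sequence on $R$, and the maximal ideal $\m_R$ is the radical of $(X)R$.
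An \emph{extension} of $R$ is an admissible algebra $R'$ together with a
homomorphism of $T$-algebras $R\to R'$, which need not be injective.
\end{defn}

The algebra $T_\perf$ is admissible, and every extension is a local
homomorphism. For an admissible $R$ with residue field $\kappa$, let
$\rho:\W(R)\to\W(\kappa)$ be the natural map. It kills $[b]$ for every
$b\in\m_R$. In particular it kills the $X_i$, so $\rho(F)$ has valuation $e$.

\begin{lem}\label{solve}
Let $R$ be admissible, with residue field $\kappa$.
\begin{enumerate}
\item[{\rm (a)}] A perfect $R$-algebra on which $X$ is a regular sequence maps
to an extension of $R$.
\item[{\rm (b)}] Let $\Phi_1,\dots,\Phi_N\in R[Y_1,\dots,Y_N]_\perf$. If their
common zeros in $\overline\kappa^N$ form a finite nonempty set, then they have
a common zero in an extension of $R$.
\item[{\rm (c)}] Consider a finite system of polynomial equations over $\W(R)$,
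in which some of the unknowns are required to be Teichm\"uller elements.
Suppose that for every $K\gg0$ it can be solved modulo $p^K$ in $\W(R_K)$, for
some extension $R_K$. Then it can be solved in $\W(R')$ for some extension $R'$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Localize at a prime that is minimal over $(X)$.

\medskip

\noindent (b) After substituting $Y_i^{p^n}$ for $Y_i$, we may assume that the
$\Phi_i$ are polynomials. Let $\q$ be a maximal ideal of $R[Y]$ containing
$\m_R$ and all the $\Phi_i$. The ring $\kappa[Y]/(\Phi)$ has dimension zero, so
the $\Phi_i$ form a regular sequence in $\kappa[Y]_\q$. Consequently
$S=R[Y]_\q/(\Phi)$ is flat over $R$ \cite[11.3.8]{EGA}. The perfection of $S$
is a direct limit of copies of $S$, in which the $R$-algebra structure is
twisted by powers of the Frobenius automorphism of $R$. Hence $S_\perf$ is flat
and local over $R$, and (a) applies.

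\medskip

\noindent (c) The ring $S=\prod_KR_K/\bigoplus_KR_K$ is perfect. It is the
direct limit of the products $\prod_{K\ge n}R_K$, on each of which $X$ is a
regular sequence. Moreover $1\notin(X)S$, since $1\notin(X)R_K$ for all $K$. So
$X$ is a regular sequence on $S$. The approximate solutions define a tuple in
$\prod_K\W(R_K)=\W(\prod_KR_K)$, whose prescribed entries are Teichm\"uller
elements. Substitute it into one of the equations. The $i$-th digit of the
result vanishes in $R_K$ for all $K>i$, and hence in $S$. So the tuple is an
exact solution in $\W(S)$, and (a) applies.
\end{proof}

\begin{lem}\label{roots}
Let $R$ be admissible.
\begin{enumerate}
\item[{\rm (a)}] There is an extension $R'$ such that
$F=\varepsilon\prod_{\nu=1}^e(p+[\lambda_\nu])$ in $\W(R')$, with $\varepsilon$
a unit and all $\lambda_\nu\in\m_{R'}$.
\item[{\rm (b)}] Let $\xi=p+[\lambda]$ with $\lambda\in\m_R$, and let
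$f\in\W(R)[Y]$ be monic of degree $n\ge1$. There are an extension $R'$ and
elements $b_1,\dots,b_n\in R'$ such that
$f\equiv\prod_{j=1}^n(Y-[b_j])$ modulo $\xi\W(R')[Y]$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Fix $K>e$. Take the $K+1$ unknowns $\lambda_1,\dots,\lambda_e$,
$\varepsilon_0,\dots,\varepsilon_{K-e-1}$ and $\eta$, and put
$\varepsilon=\sum_{i<K-e}[\varepsilon_i]p^i$. We impose $K+1$ equations: the
first $K$ digits of
$$F-\varepsilon\prod_{\nu=1}^e(p+[\lambda_\nu])$$
vanish, and $\varepsilon_0\eta=1$. The digits are computed over the perfection
of the polynomial ring over $R$ in the unknowns, so the system has the form
considered in Lemma \ref{solve} (b).

Consider a solution over a perfect field containing $\kappa$. There
$\varepsilon$ is a unit, and the valuation of $\prod(p+[\lambda_\nu])$ is the
number of indices with $\lambda_\nu=0$. Since $\rho(F)$ has valuation $e<K$,
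all the $\lambda_\nu$ vanish. Then $\varepsilon\equiv\rho(F)/p^e$ modulo
$p^{K-e}$, which determines the remaining unknowns. These values do solve the
system, so it has exactly one solution over $\overline\kappa$.

By Lemma \ref{solve} (b), the equations
$F=\varepsilon\prod(p+[\lambda_\nu])$ and $\varepsilon\varepsilon'=1$ can be
solved modulo $p^K$ over an extension. By Lemma \ref{solve} (c) they can be
solved exactly over an extension $R'$. The same valuation argument, over the
residue field of $R'$, shows that $\lambda_\nu\in\m_{R'}$.

\medskip

\noindent (b) Fix $K\ge2$. Take the $nK$ unknowns $b_1,\dots,b_n$ and $w_{ji}$,
where $0\le j<n$ and $0\le i<K-1$, and put $w_j=\sum_{i<K-1}[w_{ji}]p^i$. We
impose $nK$ equations: the first $K$ digits vanish in each of the $n$
coefficients of degree less than $n$ of
$$f-\prod_{j=1}^n(Y-[b_j])-\xi\sum_{j=0}^{n-1}w_jY^j.$$
Over $\overline\kappa$ the element $\xi$ becomes $p$. The equations then say
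that $b_1,\dots,b_n$ are the roots of the image of $f$ in $\kappa[Y]$, in some
order, and they determine the $w_{ji}$ uniquely from the $b_j$. The set of
solutions is therefore finite and nonempty. Apply Lemma \ref{solve} (b) and (c).
\end{proof}

The next lemma says that, after extensions, $p+[\lambda]$ behaves like a prime
element.

\begin{lem}\label{prime}
Let $R$ be admissible and let $\xi=p+[\lambda]$ with $\lambda\in\m_R$. Suppose
that $y_1,\dots,y_n\in\W(R)$ satisfy $y_1\cdots y_n\in\xi\W(R)$. Then
$y_j\in\xi\W(R')$ for some index $j$ and some extension $R'$.
\end{lem}

\begin{proof}
Applying Lemma \ref{roots} (b) to the polynomials $Y-y_j$, we may assume that
$y_j=[h_j]$ with $h_j\in R$. For a perfect $T$-algebra $S$ put
$$\mathfrak I(S)=\bigcap_{N}(X)^NS=\bigcap_{N}(X_1^{p^N},\dots,X_d^{p^N})S.$$
The second description shows that this ideal is closed under taking $p$-th
roots.

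First we show that $h_1\cdots h_n\in\mathfrak I(R)$. Suppose that $[h]=\xi w$,
and write $w=[h']+pw'$. Reduction modulo $p$ gives $h=\lambda h'$. The equation
$$[h]=[\lambda h']+p([h']+\xi w')$$
then gives $[h']\in\xi\W(R)$. By iteration $h\in\lambda^NR$ for all $N$. As a
power of $\lambda$ lies in $(X)R$, we obtain $h\in\mathfrak I(R)$.

Next let $hh'\in\mathfrak I(R)$ and $h\notin\mathfrak I(R)$. We claim that
$h'\in\mathfrak I(R')$ for some extension $R'$. View the product
$R^{\mathbb N}$ as an $R$-algebra diagonally, and put
$\eta=(h^{1/p^i})_{i\in\mathbb N}$. If $\eta^{p^m}\in(X)R^{\mathbb N}$ for some
$m$, then $h\in(X_1^{p^{i-m}},\dots,X_d^{p^{i-m}})R$ for all $i\ge m$, contrary
to our assumption. So $\eta$ is not nilpotent modulo $(X)$, and $X$ is a regular
sequence on the perfect ring $S=R^{\mathbb N}[1/\eta]$. The $i$-th component of
$\eta h'$ is a multiple of $(hh')^{1/p^i}$, so it lies in $\mathfrak I(R)$. The
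ideals $(X)^N$ are finitely generated, hence
$\eta h'\in\mathfrak I(R^{\mathbb N})$ and $h'\in\mathfrak I(S)$. The claim
follows from Lemma \ref{solve} (a).

By induction on $n$ we may now assume that $h_j\in\mathfrak I(R)$ for some $j$.
Then $h_j$ vanishes in the $(X)$-adic completion $\widehat R$. The sequence $X$
is regular on $\widehat R$ by \cite[Theorem 8.5.1]{BH}. Also $\widehat R$ is
perfect, because Frobenius maps $R/(X_1^{p^N},\dots,X_d^{p^N})$ isomorphically
onto $R/(X_1^{p^{N+1}},\dots,X_d^{p^{N+1}})$. One more application of Lemma
\ref{solve} (a) finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition $\ref{key}$]
We start from $R=T_\perf$ and replace $R$ by an extension finitely many times.
Relations already obtained persist under such replacements. By Lemma
\ref{roots} (a) we may assume that $F=\varepsilon\xi_1\cdots\xi_e$, where
$\varepsilon$ is a unit and $\xi_\nu=p+[\lambda_\nu]$ with $\lambda_\nu\in\m_R$.

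Fix $\nu$, and let $f=Y^n+c_1Y^{n-1}+\cdots+c_n$ be formed from the relation
satisfied by $u_\nu$. By Lemma \ref{roots} (b) we may assume that
$f\equiv\prod_j(Y-[b_j])$ modulo $\xi_\nu$. In the residue field of $R$ this
reads $Y^n=\prod_j(Y-\overline{b_j})$, so every $b_j$ lies in $\m_R$.
Furthermore
$$\prod_{j=1}^n(u_\nu-g[b_j])\equiv
u_\nu^n+c_1gu_\nu^{n-1}+\cdots+c_ng^n\equiv0\pmod{\xi_\nu},$$
since $\xi_\nu$ divides $F$. By Lemma \ref{prime} we may assume that
$u_\nu-g[b_j]\in\xi_\nu\W(R)$ for some $j$. Put $\beta_\nu=[b_j]$.

Having done this for every $\nu$, let $B=\W(R)$ and let $\kappa$ be the residue
field of $R$. Property (a) holds because $B$ is $p$-torsion-free and $B/pB=R$.
Property (b) holds because $\rho$ kills the Teichm\"uller lifts of the elements
of $\m_R$. Finally $\prod_\nu(u_\nu-g\beta_\nu)\in\xi_1\cdots\xi_eB=FB$.
\end{proof}

\section{Reduction numbers and blowup algebras}

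We now solve the second half of Problem \ref{prob}, for ideals that need not be
$\m$-primary. Let $\mathcal R(I)=A[It]$ and $\mathcal R'(I)=A[It,t^{-1}]$, so
that $\mathrm G(I)=\mathcal R'(I)/(t^{-1})$.

\begin{thm}\label{reduction}
Let $A$ be unmixed, let $I$ be a proper ideal of positive height, and let $J$
be any reduction of $I$.
\begin{enumerate}
\item[{\rm (a)}] $r_J(I)<\min\{e(\mathcal R(I)),\,e(\mathrm G(I))\}$.
\item[{\rm (b)}] If $I$ is $\m$-primary, then $r_J(I)\le e_0(I)-1$.
\item[{\rm (c)}] If $I$ is $\m$-primary and $I\subseteq\m^o$ with $o\ge2$, then
$r_J(I)<e_0(I)/(o-1)$.
\end{enumerate}
\end{thm}

\begin{proof}
(a) We may assume that $A$ is complete. Let $B$ be either $\mathcal R(I)$ or
$\mathcal R'(I)$, with graded maximal ideal $\M$. Every associated prime of $B$
has the form $\P=\p A[t,t^{-1}]\cap B$ with $\p\in\Ass(A)$. The ring $B/\P$ is
the corresponding algebra of a nonzero ideal of the $d$-dimensional domain
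$A/\p$, so $\dim(B/\P)_\M=d+1$. Since $B_\M$ is a homomorphic image of a
regular local ring, it is unmixed.

Let $\b$ be the ideal of $B$ generated by $\m$ and $Jt$, together with $t^{-1}$
in the second case. It is a reduction of $\M$, so its multiplicity is
$n=e(B)$. Theorem \ref{main} gives $\M^n\subseteq\b$. Taking components of
degree $n$, we get
$$I^n\subseteq JI^{n-1}+\m I^n+I^{n+1}.$$
Hence $I^n=JI^{n-1}$ by Nakayama's lemma. It remains to note that
$e(\mathcal R'(I))\le e(\mathrm G(I))$, because $t^{-1}\in\M$ is a
nonzerodivisor.

\medskip

\noindent (b) Here $\m\mathrm G(I)$ is nilpotent, so $e(\mathrm G(I))=e_0(I)$.

\medskip

\noindent (c) Let $\mu_j$ be the mixed multiplicity of $d-j$ copies of $\m$ and
$j$ copies of $I$. Verma's formula \cite{Ve} states that
$e(\mathcal R(I))=\sum_{j=0}^{d-1}\mu_j$. Mixed multiplicities are homogeneous
in each ideal and do not increase when an ideal is enlarged
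\cite[Chapter 17]{HS}. Hence $o^{d-j}\mu_j\le e_0(I)$, and therefore
$e(\mathcal R(I))\le e_0(I)\sum_{i=1}^do^{-i}<e_0(I)/(o-1)$.
\end{proof}

Without unmixedness the arithmetic degree again takes the place of the
multiplicity.

\begin{cor}
Let $A$ be any Noetherian local ring, and let $J$ be a reduction of an
$\m$-primary ideal $I$. Then $r_J(I)<\adeg_I(A)$.
\end{cor}

\begin{proof}
We may assume that $A$ is complete. For $\p\in\Ass(A)$ put
$e_\p=e_0(I,A/\p)$. Then
$$I^{e_\p}=JI^{e_\p-1}+(\p\cap I^{e_\p}).$$
This is trivial for $\p=\m$, and otherwise it is Theorem \ref{reduction} (b)
for $A/\p$. Raise this equality to the power $n_\p$ and multiply over all $\p$.
By Lemma \ref{product} we obtain $I^n\subseteq JI^{n-1}$ for $n=\adeg_I(A)$.
\end{proof}

\begin{rem}
Asgharzadeh \cite{As} shows that the reduction numbers of the maximal ideals of
the localizations of a local ring have a common bound. If $A$ is excellent and
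unmixed, one can take $e_0(\m)-1$ as this bound. Indeed, each $A_\p$ is unmixed,
and its multiplicity is at most that of $A$ by \cite[(40.1)]{N}.
\end{rem}

\section{Reduction numbers and $e_1(I)$}

In this section $d>0$, and $I$ is an $\m$-primary ideal having the parameter
ideal $Q$ as a reduction. We bound $r_Q(I)$ by first Hilbert coefficients. For
Cohen--Macaulay rings of dimension at most two this was done in \cite{R}, and
extensions of that work are given in \cite{GGHV}.

\begin{prop}
If $A$ is unmixed, then
$$r_Q(I)\le e_1(I)-e_1(Q)+\ell_A(A/I)-1.$$
In particular $r_Q(\m)\le e_1(\m)-e_1(Q)$ when $I=\m$.
\end{prop}

\begin{proof}
Goto and Nishida \cite[Theorem 3.1]{GN} proved that
$e_0(I)-\ell_A(A/I)\le e_1(I)-e_1(Q)$ in every Noetherian local ring. Combine
this with Theorem \ref{reduction} (b).
\end{proof}

In the Cohen--Macaulay case the term $\ell_A(A/I)$ can be removed. We apply
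Corollary \ref{graded} to the components of a conductor, and estimate their size
by the duality argument that bounds the conductor of a curve by twice its
$\delta$-invariant. The module $\mathcal R'/\mathcal F$ in the proof is the
Sally module of \cite{V1}.

\begin{thm}\label{chern}
Let $A$ be Cohen--Macaulay and put $s=e_1(I)-e_0(I)+\ell_A(A/I)$. If
$I^2\ne QI$, then
$$r_Q(I)\le e_1(I)+s-1.$$
Consequently $r_Q(I)<2e_1(I)$ whenever $I\ne Q$.
\end{thm}

\begin{proof}
Let $k=A/\m$, $\mathcal T=\mathcal R'(Q)$ and $\mathcal R'=\mathcal R'(I)$, and
put $\mathcal F=\mathcal T+It\,\mathcal T\subseteq\mathcal R'$. Thus
$\mathcal F_n=IQ^{n-1}$ for $n\ge1$. Since $Q$ is generated by a regular
sequence, we have
$$\mathcal T/t^{-1}\mathcal T\cong(A/Q)[Z_1,\dots,Z_d],\qquad
t\mathcal T/\mathcal F\cong(A/I)[Z_1,\dots,Z_d].$$
Hence $\p=(\m,t^{-1})\mathcal T$ is a prime with $\mathcal T/\p=k[Z]$. The chain
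$\mathcal F\subseteq t\mathcal T\subseteq t^2\mathcal T\subseteq\cdots$ shows
that $\p$ is the only associated prime of the $\mathcal T$-module
$A[t,t^{-1}]/\mathcal F$.

Put $V=\mathcal T_\p$, $U_1=\mathcal F_\p$ and $U=\mathcal R'_\p$. The finite
graded $\mathcal T$-module $\mathcal R'/\mathcal T$ is killed by a power of
$\p$, and its components $I^n/Q^n$ have length
$e_1(I)\binom{n+d-2}{d-1}+\cdots$ for large $n$. Therefore
$$\ell_V(U/V)=e_1(I),\qquad\ell_V(U_1/V)=\ell_A(I/Q),\qquad\ell_V(U/U_1)=s.$$
In particular $0\le s\le e_1(I)$, and $e_1(I)>0$ if $I\ne Q$. Also $s=0$ forces
$\mathcal R'=\mathcal F$, that is, $I^2=QI$. So the last assertion follows from
the first, and we may assume that $s>0$.

Let $\c=\{b\in\mathcal R'\mid b\mathcal R'\subseteq\mathcal F\}$, a proper graded
ideal of $\mathcal R'$ contained in $\mathcal F$. The ring $B=\mathcal R'/\c$
embeds into a finite direct sum of copies of $\mathcal R'/\mathcal F$. So its
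associated primes $\P_1,\dots,\P_h$, viewed in $\mathcal R'$, all lie over $\p$,
and $B$ embeds into the Artinian ring $B_\p=\prod_iB_{\P_i}$. Let $n_i$ be the
least integer with $\P_i^{n_i}B_{\P_i}=(0)$. Then
$\prod_i\P_i^{n_i}\subseteq\c$.

The ring $\mathcal R'/\P_i$ is a standard graded domain over $k$, finite over
$k[Z]$. Let $f_i$ be its rank over $k[Z]$, which is its degree. Corollary
\ref{graded} gives $(It)^{f_i}\subseteq Qt\,\mathcal R'+\P_i$. It follows that
$(It)^n\subseteq Qt\,\mathcal R'+\c$ for all $n\ge\sum_in_if_i$. In degree $n$
this reads
$$I^n\subseteq QI^{n-1}+IQ^{n-1},$$
and the right side equals $QI^{n-1}$ if $n\ge2$. Since $e_1(I)+s\ge2$, it now
suffices to prove that $\sum_in_if_i\le e_1(I)+s$.

Let $E$ be the injective hull of the residue field $k(Z)$ of $V$, and put
$\Omega=\Hom_V(U/U_1,E)$, a module of length $s$. For each $i$ choose $w_i\in U$
whose class in $B_\p$ is a nonzero element of $\P_i^{n_i-1}B_{\P_i}$. Then
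$w_iU\not\subseteq U_1$, so the maps $\varphi\in\Omega$ that vanish on $w_iU$
form a proper submodule. As $k(Z)$ is infinite, some $\varphi\in\Omega$ lies
outside all these submodules. Put
$$\a=\{w\in U\mid\varphi(wU)=0\}.$$
The ring $U/\a$ is a quotient of $B_\p$ in which every $w_i$ survives. In its
$i$-th local factor the powers of $\P_i$ give a chain with $n_i$ nonzero
quotients, each of length at least $f_i$ over $V$. Hence
$\sum_in_if_i\le\ell_V(U/\a)$. On the other hand, $v\mapsto v\varphi$ embeds
$V/(\a\cap V)$ into $\Omega$. Thus
$$\ell_V(U/\a)\le\ell_V(U/V)+\ell_V(V/(\a\cap V))\le e_1(I)+s,$$
which completes the proof.
\end{proof}

\end{document}
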